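\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wg}{\widetilde g}

\begin{document}

\title{Einstein Metrics on Stabilized Products of 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every product of $k\ge 2$ closed oriented 3-manifolds carries Einstein metrics after connected sum with one simply connected manifold, which depends only on $k$. In dimension six this manifold is $(S^2\times S^4)\#(S^3\times S^3)$.
\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the existence of Einstein metrics on closed manifolds whose diffeomorphism type is given in advance. The metrics we construct have negative scalar curvature, and are scaled so that
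\begin{equation}\label{ein}
\Ric_g=-2g .
\end{equation}

It is a long-standing question whether there is any topological obstruction to Einstein metrics in dimension five or more, cf.\ \cite{Be}. In dimension four, products of surfaces already exhibit one. By a theorem of Berger, a closed Einstein 4-manifold has $\chi\ge0$, with equality only if it is flat. Hence $F\times S^2$ has no Einstein metric if $F$ is a surface of positive genus. No bounded amount of surgery removes this obstruction: for any closed 4-manifold $\Sigma$, the manifold $(F\times S^2)\#\Sigma$ has $\chi<0$ once the genus of $F$ is large.

We show that products of 3-manifolds have no obstruction of this kind. For $k\ge2$, let
\begin{equation}\label{sigma}
\Sigma_k=\mathop{\#}_{j=0}^{k-1}\ \binom{k-1}{j}\,\big(S^{j+2}\times S^{3k-j-2}\big),
\end{equation}
where the binomial coefficient is the number of copies of the summand. Thus $\Sigma_2=(S^2\times S^4)\#(S^3\times S^3)$. Connected sum with $\Sigma_k$ is the effect of a single surgery along a $k$-torus lying in a ball. It changes neither the fundamental group nor the Euler characteristic. Our main result is as follows.

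\begin{theorem}\label{main}
Let $M_1,\dots,M_k$, $k\ge2$, be closed, connected, oriented $3$-manifolds. Then the smooth manifold
$$(M_1\times\dots\times M_k)\,\#\,\Sigma_k$$
admits infinitely many pairwise non-isometric Einstein metrics satisfying \eqref{ein}.
\end{theorem}

The factors are arbitrary. They may be flat, nil or solv manifolds, they may be reducible, and they need not be geometric. For example,
\begin{equation}\label{torus}
T^6\,\#\,(S^2\times S^4)\,\#\,(S^3\times S^3)
\end{equation}
is a parallelizable Einstein manifold of negative scalar curvature, with fundamental group $\Z^6$ and a map of degree one to $T^6$.

Theorem \ref{main} does not answer the existence question for the products themselves. In particular, we do not know if $T^6$ has a non-flat Einstein metric. Proposition \ref{obs} shows that no variant of our surgery can produce one.

\medskip

Let us compare this with earlier work; see \cite{Le} for a recent survey. The classical closed Einstein manifolds of negative scalar curvature are locally symmetric spaces, K\"ahler-Einstein manifolds \cite{Au}, \cite{Ya}, and their products. Anderson \cite{An} and Bamler \cite{Ba} constructed Einstein metrics on long Dehn fillings of cusped hyperbolic manifolds. Fine and Premoselli \cite{FP}, and Hamenst\"adt and J\"ackel \cite{HJ}, did so on branched covers of hyperbolic manifolds. These Dehn fillings and branched covers are aspherical. The manifolds in Theorem \ref{main} are neither aspherical nor K\"ahler, cf.\ \S4.2. In positive scalar curvature, Einstein metrics have recently been found on infinite families of connected sums in dimension four \cite{Oz}, \cite{LS}, \cite{BL}, \cite{CS}; there the fundamental group is necessarily finite. We know of no earlier result which makes every member of a class as varied as that of Theorem \ref{main} Einstein by a bounded amount of surgery.

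\medskip

The analytic part of the proof is a surgery theorem for products of hyperbolic 3-manifolds. Let $Y_1,\dots,Y_k$ be closed oriented hyperbolic 3-manifolds and let $Z=Y_1\times\dots\times Y_k$. The product metric $g_Z$ satisfies \eqref{ein}. Let $\gamma_i$ be a shortest closed geodesic in $Y_i$, of length $\ell_i$, whose holonomy is a rotation by an angle $\theta_i\in\R$. Then $T=\gamma_1\times\dots\times\gamma_k$ is a flat torus in $Z$. Suppose that $p_i$, $m_i$ are positive integers such that $\gcd(p_1,\dots,p_k)=1$ and
\begin{equation}\label{hyp}
p_i\ell_i\le\eta,\qquad |p_i\theta_i-2\pi m_i|\le\eta,\qquad \eta^{-1}\le m_i\le\eta\,p_i,\qquad 1\le i\le k .
\end{equation}
Write $T=S^1\times T^{k-1}$, with $S^1$ in the class $c=(\gamma_1^{p_1},\dots,\gamma_k^{p_k})$. Let $Z_c$ be obtained from $Z$ by replacing a neighborhood $S^1\times T^{k-1}\times D^{2k}$ of $T$ by $D^2\times T^{k-1}\times S^{2k-1}$, with the framing specified in \S2.1.

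\begin{theorem}\label{glue}
For each $k\ge2$ there is $\eta>0$ such that, whenever \eqref{hyp} holds, $Z_c$ admits an Einstein metric satisfying \eqref{ein}.
\end{theorem}

To prove this, we replace a neighborhood of $T$ by a twisted quotient of the product of $\R^{k-1}$ with a small Riemannian Schwarzschild black hole, and then perturb. We take two techniques from Anderson's paper \cite{An}. One is the use of a twisted quotient of a black hole metric as the filling. The other is to unwrap the collapsed directions, so that blow-up limits acquire continuous symmetry. Here the conditions \eqref{hyp} make the deck group almost dense in a group of translations and rotations. As a result, only time-independent deformations of the black hole need to be understood, and its translational zero modes are excluded.

Ricci-flat black holes have also been used recently as bubbles in positive curvature, see \cite{Ke}, \cite{Fi}.

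To pass from Theorem \ref{glue} to Theorem \ref{main}, we construct for each $M_i$ a hyperbolic manifold $Y_i$ which is homology cobordant to it. The kernel of $\pi_1(Y_i)\to\pi_1(M_i)$ is perfect, and is normally generated by a high power $\gamma_i^{p_i}$ satisfying \eqref{hyp}. This uses a theorem of Myers \cite{My} on concordance, applied in the connected sum of $M_i$ with a lens space. The one surgery then kills all $k$ kernels at once, and the $s$-cobordism theorem identifies the result.

\medskip

In \S2 we collect the geometric and topological facts that are needed. Theorems \ref{glue} and \ref{main} are proved in \S3. In \S4 we discuss some properties of the examples and the limits of the method. Appendix A contains the proof of a rigidity lemma for the black hole metric.

\section{Background Material.}

Throughout, $d=2k\ge4$, and $C$ denotes constants depending only on $k$. Constants $C_j$ may also depend on $j$. We assume \eqref{hyp}, with $\eta$ small.

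\medskip

{\bf \S 2.1.} In Fermi coordinates $(t_i,x_i)\in\R\times{\mathbb C}$ about a lift of $\gamma_i$, with $\phi_i=\arg x_i$, the hyperbolic metric is
$$\cosh^2|x_i|\,dt_i^2+d|x_i|^2+\sinh^2|x_i|\,d\phi_i^2,$$
and $\gamma_i$ acts by $(t_i,x_i)\mapsto(t_i+\ell_i,e^{\sqrt{-1}\theta_i}x_i)$. Put $t=(t_i)\in\R^k$, and $x=(x_i)=r\omega\in\R^d$ with $\omega\in S^{d-1}$. The group $G=\R^k\times U(1)^k$ acts isometrically, by translating $t$ and rotating the $x_i$. The $\gamma_i$ generate a discrete subgroup $\Lambda\simeq\Z^k$ of $G$.

Short geodesics have wide embedded tubes \cite{Me}, so $\{r<5\}/\Lambda$ embeds in $Z$. On this tube, with $g_0=|dt|^2+|dx|^2$,
\begin{equation}\label{fermi}
|\partial^j(g_Z-g_0)|\le C_jr^{2-j}.
\end{equation}
Let $v=\ell_1\cdots\ell_k$ be the volume of $T$. The volume form of the tube pushes forward to a measure comparable to $v\,r^{d-1}dr$.

The element $c\in\Lambda$ translates $t$ by a vector of length $\beta\le C\eta$, and rotates $x_i$ by the angle
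$$\alpha_i=p_i\theta_i-2\pi m_i,\qquad |\alpha|\le C\eta .$$
Choose orthonormal coordinates $t=(\tau,y)\in\R\times\R^{k-1}$ in which this vector is $(\beta,0)$, and set
$$J=\beta^{-1}\sum\alpha_i\,\partial_{\phi_i}.$$
The flow of $\partial_\tau+J$ at time $\beta$ is $c$. Since $c$ is primitive in $\Lambda$, this flow is a free circle action on the tube. The manifold $Z_c$ is obtained by deleting $\{r<\ep\}$, for any small $\ep$, and collapsing each orbit in $\{r=\ep\}$ to a point. This fixes the framing in Theorem \ref{glue}.

Let $R(h)$ denote the action of the curvature tensor on symmetric bilinear forms, normalized by $R(g)=\Ric_g$.

\begin{lemma}\label{basic}
The following hold for $\eta$ small.

{\rm (i)} Every element of $G$ differs from an element of $\Lambda$ by a translation of length at most $C\eta\beta$ and a rotation by angles at most $C\eta$.

{\rm (ii)} Every ball of radius $s\le1$ in $Z$ has volume at least $C^{-1}s^{3k}v$.

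{\rm (iii)} Every symmetric bilinear form $h$ on $Z$ satisfies
$$\int_Z|\nabla h|^2-2\langle R(h),h\rangle\ \ge\ \tfrac14\int_Z|\nabla h|^2+|h|^2 .$$
\end{lemma}

\begin{proof}
(i) Work in one factor and drop the index. By \eqref{hyp}, $6m/p\le\theta\le7m/p\le 7\eta$. As $j$ runs over the integers in an interval of length $2p/m$, the angle $j\theta$ therefore makes a full turn, in steps of size at most $7\eta$. Meanwhile $j\ell$ varies by at most $2p\ell/m\le2\eta\beta$.

(ii) We may assume that $2s$ is less than the Margulis constant. The elements of $\pi_1(Y_i)$ moving a given point of ${\mathbb H}^3$ by at most $2s$ then lie in a cyclic group, whose generator has translation length at least $\ell_i$. There are at most $C/\ell_i$ of them. Thus $s$-balls in $Y_i$ have volume at least $C^{-1}s^3\ell_i$, and (ii) follows by taking products.

(iii) We use Koiso's argument \cite{Ko}, \cite[Ch.~12]{Be}. On a closed hyperbolic 3-manifold, the Weitzenb\"ock formulas give $\int|\nabla h|^2\ge3\int|h|^2$ for trace-free symmetric forms, and $\int|\nabla\xi|^2\ge2\int|\xi|^2$ for 1-forms. The symmetric forms on $Z$ split into parallel subbundles of three types: trace-free forms on $TY_i$, multiples of $g_{Y_i}$, and mixed forms in $T^*Y_i\otimes T^*Y_j$. On these, $R$ acts by $1$, $-2$ and $0$ respectively. For the second type the claim is clear. For the first and third, apply the two inequalities on the slices $Y_i\times\{pt\}$ and integrate over the other factors.
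\end{proof}

{\bf \S 2.2.} The Riemannian Schwarzschild-Tangherlini metric \cite{Ta} of radius $\ep$ is
\begin{equation}\label{bh}
g_{BH}=f^{-1}dr^2+f\,d\tau^2+r^2|d\omega|^2,\qquad f=1-(\ep/r)^{d-2},\qquad r\ge\ep .
\end{equation}
If $\tau$ has period $4\pi\ep/(d-2)$, this is a smooth, complete, Ricci-flat metric on $\R^2\times S^{d-1}$. The function $r$ is smooth, and the horizon $\{r=\ep\}$ is the zero set of $\partial_\tau$. The following lemma is proved in Appendix A.

\begin{lemma}\label{rigid}
Let $d\ge4$. Let $h$ be a smooth symmetric form on $(\R^2\times S^{d-1},g_{BH})$ which is invariant under translation in $\tau$ and under $\omega\mapsto-\omega$. If
$$\nabla^*\nabla h-2R(h)=0\quad\text{and}\quad |h|=O(r^{-1/2}),$$
then $h=0$.
\end{lemma}

{\bf \S 2.3.} We use the Bianchi gauge, as in \cite{Bi}. Let $B_g=\delta_g+\frac12d\tr_g$. Given a background metric $\wg$, put
$$\Phi(g)=\Ric_g+2g+\delta_g^*B_{\wg}(g).$$
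Then
\begin{equation}\label{expand}
\Phi(\wg+h)=\Phi(\wg)+\tfrac12Lh+Q(h),
\end{equation}
where $\Phi(\wg)=\Ric_{\wg}+2\wg$ and
$$Lh=\nabla^*\nabla h-2R(h)+\Ric\circ h+h\circ\Ric+4h .$$
The operator $L$ is elliptic and self-adjoint. Wherever $\wg$ satisfies \eqref{ein}, it equals $\nabla^*\nabla-2R$. The remainder has the form
\begin{equation}\label{Q}
Q(h)=A_1(h)*h*\nabla^2h+A_2(h)*\nabla h*\nabla h,
\end{equation}
where $A_1$, $A_2$ are universal smooth functions on $\{|h|<1\}$. If $\Phi(g)=0$, then the Bianchi identity shows that $\xi=B_{\wg}(g)$ satisfies
\begin{equation}\label{gauge}
\nabla_g^*\nabla_g\xi-\Ric_g(\xi)=0 .
\end{equation}

{\bf \S 2.4.} We need two theorems on 3-manifolds. The first is due to Myers \cite{My}: every knot in a closed oriented 3-manifold $M$ is smoothly concordant, in $M\times[0,1]$, to a knot whose complement has a complete hyperbolic metric of finite volume.

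The second is Thurston's Dehn surgery theorem \cite{Th}, \cite{NZ}. Let $N$ be the exterior of such a knot. For all but finitely many slopes $\sigma$, the filling $N(\sigma)$ is hyperbolic, and the core of the filling is its shortest closed geodesic. As $\sigma\to\infty$, the manifolds $N(\sigma)$ converge smoothly on compact sets to the complete structure on the interior of $N$. The group $H_1(\partial N)$ acts on the universal cover of the punctured tube about the core, by translations in $t+\sqrt{-1}\phi$. This defines a homomorphism $H_\sigma:H_1(\partial N)\to{\mathbb C}$, and
\begin{equation}\label{hol}
H_\sigma(\sigma)=2\pi\sqrt{-1},\qquad \lim_{\sigma\to\infty}H_\sigma(\kappa)=0\ \text{ for each fixed }\kappa\in H_1(\partial N).
\end{equation}

For Whitehead torsion and the $s$-cobordism theorem we refer to \cite{Mi}. Let $W$ be a compact cobordism, $\partial_0W$ one of its ends, and $\pi_1(W)\to\Gamma$ a homomorphism. Call $(W,\partial_0W)$ {\it $\Gamma$-trivial} if the complex $C_*(W,\partial_0W;\Z\Gamma)$ is acyclic and has zero torsion in ${\rm Wh}(\Gamma)$.

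\begin{lemma}\label{exchange}
Suppose $W=E\cup(U\times[0,1])$ and $W'=E\cup(U'\times[0,1])$, where $U$, $U'$ are compact manifolds with $\partial U=\partial U'$, glued to $E$ along $\partial U\times[0,1]$. Suppose that a homomorphism $\pi_1(E)\to\Gamma$ extends over both $W$ and $W'$. If $(W,\partial_0W)$ is $\Gamma$-trivial, then so is $(W',\partial_0W')$.
\end{lemma}

\begin{proof}
Both complexes contain $C_*(E,\partial_0E;\Z\Gamma)$. The quotients are the complexes of $(U,\partial U)\times([0,1],0)$ and $(U',\partial U')\times([0,1],0)$. With product cell structures their cells cancel in pairs, so they are acyclic with zero torsion. The lemma follows from the long exact sequence and the additivity of torsion.
\end{proof}

\section{Proof of Theorem 1.1.}

Steps I--III prove Theorem \ref{glue}. In Step IV we choose the manifolds $Y_i$ and identify $Z_c$.

\medskip

{\bf Step I. The Approximate Einstein Metric.}

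\medskip

Define $\ep$ and $\rho$ by
$$\beta=\frac{4\pi\ep}{d-2},\qquad \rho=\ep^{1/2}.$$
Fix a smooth function $\psi:\R\to[0,1]$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. With $f$ as in \eqref{bh}, consider the $G$-invariant metric
\begin{equation}\label{galpha}
g_\alpha=f^{-1}dr^2+f\,d\tau^2+r^2\big|d\omega-\psi(r/\ep)J\,d\tau\big|^2+|dy|^2
\end{equation}
on $\{r>\ep\}$. For $r\ge3\ep$ this is $g_{BH}+|dy|^2$. In the rotating coordinate $\omega'=e^{-\sqrt{-1}\alpha\tau/\beta}\omega$, the element $c$ acts simply by $\tau\mapsto\tau+\beta$, and
\begin{equation}\label{galpha2}
g_\alpha=f^{-1}dr^2+f\,d\tau^2+r^2\big|d\omega'+(1-\psi(r/\ep))J\,d\tau\big|^2+|dy|^2 .
\end{equation}
For $r\le2\ep$ this is again $g_{BH}+|dy|^2$. Thus on the quotient by $\langle c\rangle$, the metric $g_\alpha$ extends smoothly to $\R^2\times S^{d-1}\times\R^{k-1}$. The circles which collapse at $r=\ep$ are the orbits of the field $\partial_\tau+J$ of \S2.1. The group $\Lambda/\langle c\rangle$ acts isometrically, and freely since it translates $y$ by a lattice. Hence
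$$\wg=\psi(r/\rho)\,g_\alpha+(1-\psi(r/\rho))\,g_Z$$
is a smooth metric on $Z_c$, equal to $g_Z$ outside $\{r\le3\rho\}$.

Fix a smooth nondecreasing function $w$ of $r$, with $w=r$ for $r\le1$ and $w=2$ for $r\ge3$. Extend it by $2$ to all of $Z_c$.

\begin{proposition}\label{approx}
The curvature of $\wg$ satisfies $|\nabla^j{\rm Rm}|\le C_jw^{-2-j}$. The form $\Phi(\wg)$ is supported in $\{r\le3\rho\}$, and
\begin{equation}\label{error}
r^j|\nabla^j\Phi(\wg)|\le C_j\big(1+|\alpha|\,\ep^{-2}\,{\bf 1}_{\{r\le3\ep\}}\big).
\end{equation}
Moreover, every Lipschitz function $u$ on $Z_c$ satisfies
\begin{equation}\label{hardy}
\int w^{-2}u^2\le C\int|\nabla u|^2+u^2 .
\end{equation}
\end{proposition}

\begin{proof}
On $\{r\le2\rho\}$ we have $\wg=g_\alpha$, which is Ricci-flat except where $2\ep\le r\le3\ep$. Since $|J|\le C|\alpha|/\ep$ on the unit sphere, in that region $\ep^{-2}g_\alpha$ differs from a fixed Ricci-flat metric by $O(|\alpha|)$ in every $C^j$ norm. For $r\ge\rho$ we have $(\ep/r)^{d-2}\le\rho^2\le r^2$. Together with \eqref{fermi}, this gives
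\begin{equation}\label{neck}
|\partial^j(\wg-g_0)|\le C_jr^{2-j},\qquad \rho\le r\le4 .
\end{equation}
The curvature bounds and \eqref{error} follow.

For the metric $g_\alpha$ one computes $\Delta\log r=r^{1-d}(r^{d-2}f)'=(d-2)r^{-2}$. By \eqref{neck}, the same formula holds for $\wg$ on $\{r\le1\}$, up to a bounded term. Thus $\Delta\log w\ge2w^{-2}-C$ and $|\nabla\log w|\le Cw^{-1}$ on all of $Z_c$. Multiplying by $u^2$ and integrating by parts, we obtain
$$2\int w^{-2}u^2\le C\int u^2+C\int w^{-1}|u||\nabla u|,$$
which implies \eqref{hardy}.
\end{proof}

{\bf Step II. Uniform Invertibility of the Linearization.}

\medskip

By Proposition \ref{approx}, there is $r_0=r_0(k)>0$ with the following property. For every $z\in Z_c$, the pullback of $w(z)^{-2}\wg$ by the exponential map is uniformly controlled, with all derivatives, on the ball of $\wg$-radius $2r_0w(z)$ in $T_zZ_c$. Pull back a symmetric form $h$ to the ball of radius $r_0w(z)$, and set
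$$|h|_{j,z}=\sum_{i\le j}w(z)^i\sup|\nabla^ih|+w(z)^{j+1/2}[\nabla^jh]_{1/2},$$
where $[\,\cdot\,]_{1/2}$ is the H\"older seminorm. Let $\Omega=\{w\ge1\}$, and define
\begin{align*}
\|h\|_2&=\sup_z w(z)^{1/2}|h|_{2,z}+v^{-1/2}\big(\|h\|_{L^2(\Omega)}+\|\nabla h\|_{L^2(\Omega)}\big),\\
\|h\|_0&=\sup_z w(z)^{5/2}|h|_{0,z}+v^{-1/2}\|h\|_{L^2(\Omega)} .
\end{align*}
These are norms on $C^{2,1/2}$ and $C^{0,1/2}$ respectively. Norms combining H\"older and $L^2$ terms are also used in \cite{HJ}.

\begin{proposition}\label{linear}
For $\eta$ sufficiently small, depending only on $k$, the operator $L$ is invertible and
\begin{equation}\label{est}
\|h\|_2\le C\|Lh\|_0 .
\end{equation}
\end{proposition}

\begin{proof}
Since $L$ has index zero, it suffices to prove \eqref{est}. Suppose it fails. Then there is a sequence of manifolds $Z_c$ with $\eta\to0$, and forms $h$ on them, such that
$$\|h\|_2=1,\qquad\|Lh\|_0\to0 .$$
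We omit the index of the sequence, and pass to subsequences freely.

Let $\zeta=1-\psi(r/2\rho)$, extended by $1$ outside the tube. On the support of $\zeta$ we have $\wg=g_Z$, so $\zeta h$ may be regarded as a form on $Z$. Lemma \ref{basic}(iii) and an integration by parts give
$$\tfrac14\int|\nabla(\zeta h)|^2+|\zeta h|^2\le\int\zeta^2\langle Lh,h\rangle+\int|\nabla\zeta|^2|h|^2 .$$
On $\{r\le1\}$ we have $|Lh||h|\le r^{-3}\|Lh\|_0$, and $r^{-3}$ is integrable against $r^{d-1}dr$. On $\Omega$ we use the Cauchy-Schwarz inequality. So the first term on the right is at most $Cv\|Lh\|_0$. The second is at most $Cv\rho^{d-3}$. Hence
\begin{equation}\label{outer}
v^{-1}\int_{\{w\ge6\rho\}}|\nabla h|^2+|h|^2\longrightarrow0 .
\end{equation}
In particular the integral terms in $\|h\|_2$ tend to zero. The Schauder estimates, applied in the tangent balls above, give
$$\sup_zw(z)^{1/2}|h|_{2,z}\le C\big(\|Lh\|_0+\sup w^{1/2}|h|\big).$$
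So there are points $z$ at which
\begin{equation}\label{point}
w(z)^{1/2}|h(z)|\ge C^{-1}.
\end{equation}
Put $s=w(z)$. There are three cases.

\medskip

{\bf Case (i).} {\it $s$ is bounded away from zero.} Then $|\nabla h|$ is uniformly bounded near $z$, so $|h|$ is bounded below on a ball of fixed radius about $z$. By Lemma \ref{basic}(ii), the volume of this ball is at least a fixed multiple of $v$. This contradicts \eqref{outer}.

\medskip

{\bf Case (ii).} {\it $s\to0$ and $s/\ep\to\infty$.} Lift to the cover with coordinates $(t,x)$, and divide these coordinates by $s$. By \eqref{galpha} and \eqref{neck}, the metrics $s^{-2}\wg$ converge smoothly on compact subsets of $\R^k\times(\R^d\setminus0)$ to the flat metric. The forms $s^{-3/2}h$ converge in $C^2_{loc}$ to a form $h_\infty$ with
$$\Delta h_\infty=0,\qquad|h_\infty|\le|x|^{-1/2}.$$
By Lemma \ref{basic}(i), every element of $G$ is a limit of rescaled deck transformations. Thus $z$ has lifts in a fixed compact set, and $h_\infty\ne0$ by \eqref{point}. For the same reason $h_\infty$ is $G$-invariant. Its components are therefore harmonic functions of $x\in\R^d\setminus0$. The singularity at the origin is removable, since $1/2<d-2$, and the components tend to zero at infinity. Hence $h_\infty=0$, a contradiction.

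\medskip

{\bf Case (iii).} {\it $s/\ep$ is bounded.} Lift to the cover $\R^2\times S^{d-1}\times\R^{k-1}$, with the coordinates of \eqref{galpha2}, and divide $r$, $\tau$, $y$ by $\ep$. Since $\alpha\to0$, the metrics $\ep^{-2}\wg$ converge smoothly on compact sets to $g_{BH}+|dy|^2$, where the black hole has radius $1$. The forms $\ep^{-3/2}h$ converge in $C^2_{loc}$ to a form $h_\infty$ with
$$\nabla^*\nabla h_\infty-2R(h_\infty)=0,\qquad|h_\infty|\le r^{-1/2}.$$
For a deck transformation with bounded rescaled translation, passing from $\omega$ to $\omega'$ alters its rotation angles by $O(|\alpha|)$. So Lemma \ref{basic}(i) shows, as before, that $h_\infty$ is non-zero, and is invariant under $U(1)^k$ and under translations in $\tau$ and $y$. Write
$$h_\infty=h_0+\sum\xi_a\cdot dy_a+\sum u_{ab}\,dy_a\,dy_b,$$
where $h_0$, $\xi_a$, $u_{ab}$ live on $\R^2\times S^{d-1}$. The equation splits, and gives $\nabla^*\nabla\xi_a=0$ and $\Delta u_{ab}=0$. These terms decay, so they vanish by the maximum principle. Since $U(1)^k$ contains the antipodal map, $h_0=0$ by Lemma \ref{rigid}. This is again a contradiction.
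\end{proof}

{\bf Step III. Perturbation to an Einstein Metric.}

\begin{proof}[Proof of Theorem \ref{glue}]
By \eqref{error},
$$\|\Phi(\wg)\|_0\le C\big(\rho^{5/2}+|\alpha|\ep^{1/2}\big)\le C\eta^{3/4}\ep^{1/2}.$$
Since $w\ge\ep$, we have $|h|_{2,z}\le\ep^{-1/2}\|h\|_2$ for all $z$. Hence, if $\ep^{-1/2}\|h\|_2$ and $\ep^{-1/2}\|h'\|_2$ are small, \eqref{Q} gives
$$\|Q(h)-Q(h')\|_0\le C\ep^{-1/2}\big(\|h\|_2+\|h'\|_2\big)\|h-h'\|_2 .$$
For the $L^2$ part of this estimate, note that each term has a factor with at most one derivative. We bound that factor in $L^2(\Omega)$ and the others in $L^\infty$.

By Proposition \ref{linear}, for $\eta$ small the map $h\mapsto-2L^{-1}(\Phi(\wg)+Q(h))$ is a contraction of a ball
\begin{equation}\label{size}
\|h\|_2\le C\eta^{3/4}\ep^{1/2}.
\end{equation}
Its fixed point gives a metric $g=\wg+h$, uniformly equivalent to $\wg$, with $\Phi(g)=0$. By elliptic regularity $g$ is smooth.

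It remains to show that $\xi=B_{\wg}(g)=B_{\wg}(h)$ vanishes. By \eqref{size},
$$|\Ric_g+2g|=|\delta_g^*\xi|\le C\eta^{3/4}w^{-2}.$$
Pair \eqref{gauge} with $\xi$ and integrate. The inequality \eqref{hardy} holds also for $g$. Applying it to $u=|\xi|$, we find
$$\int|\nabla\xi|^2+2|\xi|^2\le C\eta^{3/4}\int w^{-2}|\xi|^2\le C\eta^{3/4}\int|\nabla\xi|^2+|\xi|^2 .$$
For $\eta$ small this forces $\xi=0$, and so $\Ric_g=-2g$.
\end{proof}

By \eqref{size}, the metric $\ep^{-2}g$ is $C^2$-close to the model near the horizon. Hence
\begin{equation}\label{curv}
\sup|{\rm Rm}_g|\ge C^{-1}\beta^{-2}.
\end{equation}

\medskip

{\bf Step IV. The Diffeomorphism Type.}

\medskip

We first treat a single factor.

\begin{proposition}\label{three}
Let $M$ be a closed, connected, oriented $3$-manifold with fundamental group $\Gamma$, and fix $m\ge2$. For each sufficiently large integer $q$, put $p=mq+1$. Then there is a closed oriented hyperbolic $3$-manifold $Y$, with a shortest closed geodesic $\gamma$ of length $\ell$ and angle $\theta\in\R$, and a cobordism $W$ from $M$ to $Y$, with the following properties.

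{\rm (a)} As $q\to\infty$, one has $p\ell\to0$ and $p\theta\to2\pi m$.

{\rm (b)} The inclusion $M\to W$ is a simple homotopy equivalence.

{\rm (c)} The map $\pi_1(Y)\to\pi_1(W)=\Gamma$ is onto. Its kernel is perfect, and is the normal closure of $\gamma^p$.

{\rm (d)} $W$ contains a framed annulus $S^1\times D^2\times[0,1]$. One end is a zero-framed unknot in a ball of $M$. The other is $\gamma$, framed by the normal coordinate $e^{-\sqrt{-1}\theta t/\ell}x$.
\end{proposition}

\begin{proof}
Let $N_0$ be the exterior of an unknot in a ball of $M$, with meridian $\mu$ and longitude $\lambda$. Thus $\lambda$ bounds a disc in $N_0$. Consider the slopes
$$\kappa=m\mu-\lambda,\qquad\sigma=\mu+q\lambda .$$
They satisfy
\begin{equation}\label{slopes}
\kappa=m\sigma-p\lambda .
\end{equation}
The filling $N_0(\sigma)$ is $M$. Its core is an unknot in a ball, and $\lambda$ is the zero-framed longitude of this core. The filling $M'=N_0(\kappa)$ is the connected sum of $M$ with a lens space. Its fundamental group is $\Gamma*\Z/m$, and $\sigma$ represents a generator of $\Z/m$.

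By Myers' theorem, the core of the filling in $M'$ is concordant to a hyperbolic knot, with exterior $N$. Let $E\subset M'\times[0,1]$ be the exterior of the concordance. Its boundary is $N_0\cup(T^2\times[0,1])\cup N$, and we use the middle piece to identify slopes on $\partial N_0$ and $\partial N$. Note that $N$ and $E$ do not depend on $q$, and that $N(\kappa)=M'$.

Let $W$ be obtained from $E$ by attaching $S^1\times D^2\times[0,1]$, with $\partial D^2$ glued to $\sigma$ and $S^1$ to $\lambda$. This is a cobordism from $M$ to $Y=N(\sigma)$. For $q$ large, $Y$ is hyperbolic and the core $\gamma$ is its shortest geodesic. Choose the direction of $t$ so that $H_\sigma(\lambda)=\ell+\sqrt{-1}\theta$ with $\ell>0$. This defines $\theta$, and (d) holds. By \eqref{hol} and \eqref{slopes},
$$2\pi m\sqrt{-1}-p(\ell+\sqrt{-1}\theta)=H_\sigma(\kappa)\longrightarrow0,$$
which is (a).

Both $\lambda$ and $\sigma$ are trivial in $\pi_1(W)$, and hence so is $\kappa$. Writing $\langle\!\langle\,\cdot\,\rangle\!\rangle$ for the normal closure, we get
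$$\pi_1(W)=\pi_1(E)/\langle\!\langle\kappa,\sigma\rangle\!\rangle=\pi_1(M'\times[0,1])/\langle\!\langle\sigma\rangle\!\rangle=\Gamma,$$
and $M\to W$ is an isomorphism on $\pi_1$. In $\pi_1(Y)$ we have $\kappa=\gamma^{-p}$, by \eqref{slopes}. Therefore
$$\pi_1(Y)/\langle\!\langle\gamma^p\rangle\!\rangle=\pi_1(N)/\langle\!\langle\kappa,\sigma\rangle\!\rangle=\pi_1(M'\times\{1\})/\langle\!\langle\sigma\rangle\!\rangle,$$
and this group maps isomorphically to $\pi_1(W)$.

Now apply Lemma \ref{exchange} to $M'\times[0,1]$ and $W$, at each end in turn. It shows that $(W,M)$ and $(W,Y)$ are $\Gamma$-trivial. The first statement gives (b). The second gives $H_1(Y;\Z\Gamma)=H_1(W;\Z\Gamma)=0$. Since $H_1(Y;\Z\Gamma)$ is the abelianization of the kernel in (c), that kernel is perfect.
\end{proof}

Next we identify the effect of surgery on a torus in a ball. Write $T^k=\R^k/\Z^k$. Let
$$e_0:T^k\times D^{2k}\subset(S^1\times D^2)^k\longrightarrow(\R^3)^k$$
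be the product of $k$ standard solid tori of revolution. Let $c=(p_1,\dots,p_k)\in\Z^k$ be primitive, and choose an integral linear form $\nu$ with $\nu(c)=1$. For integers $m_1,\dots,m_k$, define a second framing of the same torus by
\begin{equation}\label{frame}
e(s,x)=e_0\big(s,\ e^{-2\pi\sqrt{-1}m_1\nu(s)}x_1,\dots,e^{-2\pi\sqrt{-1}m_k\nu(s)}x_k\big).
\end{equation}

\begin{lemma}\label{local}
Suppose $\sum(p_i+m_i)$ is odd. Regard $\R^{3k}$ as an open ball in a connected manifold $M$. Then surgery along $e$, collapsing the circles in the class $c$, yields $M\#\Sigma_k$.
\end{lemma}

\begin{proof}
Since $3k\ge2k+2$, any two embeddings of $T^k$ in $\R^{3k}$ are isotopic. Since $k<2k-1$, the maps $[T^k,SO(2k)]\to[T^k,SO(3k)]\to[T^k,SO]$ are bijective. Hence an orientation preserving embedding $T^k\times D^{2k}\to\R^{3k}$ is determined up to isotopy by the class of its derivative along $T^k\times\{0\}$ in the abelian group $[T^k,SO]$.

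For $e_0$ and $e$, this derivative is a product of constant matrices and homomorphisms $T^k\to SO(3k)$. A homomorphism is the product of its restrictions to the circles of any basis. So the class of the derivative is determined by the induced map $\Z^k\to\pi_1(SO)=\Z/2$. For $e_0$ this map is $s\mapsto\sum s_i$. For $e$ it is $s\mapsto\sum s_i+\nu(s)\sum m_i$, which by hypothesis is $1$ on $c$. Complete $c$ to an oriented basis of $\Z^k$. After adding $c$ to the other basis vectors where necessary, the map is $1$ on each of them. Reparametrized by this basis, $e$ is isotopic to $e_0$. We may thus assume that $e=e_0$ and $c=(1,0,\dots,0)$.

The surgery then yields $M\#\partial H$, where
$$H=D^{3k+1}\cup_{e_0}(D^2\times T^{k-1}\times D^{2k}).$$
A zero-framed 2-handle along the unknot embeds in the upper half of $\R^4$. Taking its product with the other $k-1$ solid tori, we see that $H$ embeds in $\R^{3k+1}$, and so is parallelizable. Collapsing $D^{3k+1}$ shows that $H$ is homotopy equivalent to $S^2\wedge T^{k-1}_+$. This is a wedge of $\binom{k-1}{j}$ spheres of dimension $j+2$, for $0\le j\le k-1$.

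Since $2(k+1)<3k+1$, these spheres may be embedded disjointly in the interior of $H$, and their normal bundles are trivial. Let $H'\subset H$ be a boundary connected sum of their tubular neighborhoods, so that $\partial H'=\Sigma_k$. The inclusion $H'\to H$ is a homotopy equivalence. The spheres have codimension at least three and $\partial H$ is simply connected, so the region between $\partial H'$ and $\partial H$ is a simply connected $h$-cobordism. Hence $\partial H$ is diffeomorphic to $\Sigma_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M=M_1\times\dots\times M_k$ and $\Gamma=\pi_1(M)$. Take $\eta$ from Theorem \ref{glue}, and fix integers $m_i\ge\eta^{-1}$ with $k+\sum m_i$ odd. Apply Proposition \ref{three} to $M_i$ and $m_i$, with $q_i$ large and even, and with $q_2$ a multiple of $p_1$. Then every $p_i$ is odd, and $p_2\equiv1$ mod $p_1$. So $c=(p_1,\dots,p_k)$ is primitive and $\sum(p_i+m_i)$ is odd. By (a), the conditions \eqref{hyp} hold when the $q_i$ are large. Hence $Z_c$ carries an Einstein metric satisfying \eqref{ein}.

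We claim that $Z_c$ is diffeomorphic to $M\#\Sigma_k$. Glue the cobordisms
$$Y_1\times\dots\times Y_{i-1}\times W_i\times M_{i+1}\times\dots\times M_k,\qquad 1\le i\le k,$$
end to end, to obtain a cobordism ${\mathcal W}$ from $M$ to $Z$. By (b), the inclusion of the incoming end into each piece is a simple homotopy equivalence. So the same holds for $M\to{\mathcal W}$. By (d), ${\mathcal W}$ contains a framed $T^k\times[0,1]$, which joins the framed torus $e_0$ in a ball of $M$ to $T\subset Z$.

Twist the framing as in \eqref{frame}, along all of $T^k\times[0,1]$. At the end $Z$, where $s_i=t_i/\ell_i$, the new normal coordinates are
$$e^{-\sqrt{-1}\,(\theta_is_i-2\pi m_i\nu(s))}\,x_i .$$
Keep these fixed and move $s$ by $c$. Then $x_i$ turns at a constant rate through the angle $p_i\theta_i-2\pi m_i=\alpha_i$. Thus the framed circles in the class $c$ are the orbits of $\partial_\tau+J$. Performing the surgery at every level of $T^k\times[0,1]$ therefore gives a cobordism ${\mathcal W}'$ ending at $Z_c$. By Lemma \ref{local}, it begins at $M\#\Sigma_k$.

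The torus has codimension $2k\ge4$, so the effect of the surgery on each fundamental group is to kill $c$. In $M$ and in ${\mathcal W}$ this class is already trivial. Hence $\pi_1(M\#\Sigma_k)=\pi_1({\mathcal W}')=\Gamma$.

For the other end, let $P_i$ be the kernel of $\pi_1(Y_i)\to\pi_1(M_i)$. In $\pi_1(Z_c)=\pi_1(Z)/\langle\!\langle c\rangle\!\rangle$, the element $\gamma_i^{p_i}$ equals a product of elements from the other factors. So it commutes with the image of $\pi_1(Y_i)$. By (c), the image of $P_i$ is then both cyclic and perfect, and so is trivial. Since $c\in\prod P_i$, it follows that $\langle\!\langle c\rangle\!\rangle=\prod P_i$. Thus $\pi_1(Z_c)\to\Gamma$ is an isomorphism.

By Lemma \ref{exchange}, the pair $({\mathcal W}',M\#\Sigma_k)$ is $\Gamma$-trivial. By duality, $H_*({\mathcal W}',Z_c;\Z\Gamma)=0$ as well. Hence ${\mathcal W}'$ is an $s$-cobordism of dimension $3k+1\ge7$, and the claim follows from the $s$-cobordism theorem.

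Finally, let all $q_i\to\infty$. Then $\beta\to0$ by (a), and by \eqref{curv} the curvatures of the resulting Einstein metrics are unbounded. So infinitely many of them are pairwise non-isometric.
\end{proof}

\section{Further Results and Remarks.}

{\bf \S 4.1.} The construction describes the geometry of the metrics. Keep the $m_i$ fixed, and let $N_i$ be the hyperbolic knot complements from the proof of Proposition \ref{three}. By \eqref{size}, $g-g_Z=O(\ep^{1/2})$ in $C^{2,1/2}$ outside the unit tube about $T$. As all $q_i\to\infty$, the Einstein metrics on the fixed manifold $M\#\Sigma_k$ therefore converge, with suitable base points, to the complete finite volume locally symmetric metric on $N_1\times\dots\times N_k$. Thus the metrics bear no relation to the geometric decompositions of the $M_i$. In the example \eqref{torus}, the limit is covered by ${\mathbb H}^3\times{\mathbb H}^3$, although the fundamental group of the manifold is abelian.

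The hypothesis $k\ge2$ is used in two essential ways. It gives $d\ge4$, and it allows $c$ to be primitive although every $p_i$ is large. The latter is what makes Lemma \ref{basic}(i) possible.

\medskip

{\bf \S 4.2.} The summand $S^2\times S^{3k-2}$ of $\Sigma_k$ shows that $M\#\Sigma_k$ is not aspherical. It also gives a non-zero class in $H^2(M\#\Sigma_k;\R)$ whose product with every class of degree two vanishes. By the hard Lefschetz theorem, $M\#\Sigma_k$ does not have the cohomology ring of a K\"ahler manifold.

The sign of the scalar curvature in Theorem \ref{main} cannot be changed in general. The manifold $T^{3k}\#\Sigma_k$ is not a torus, and its first Betti number equals its dimension. By Bochner's theorem it has no metric with $\Ric\ge0$.

\medskip

{\bf \S 4.3.} One might hope to remove $\Sigma_k$, and so obtain the torus itself, by using some other filling in place of the black hole. This is not possible.

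\begin{proposition}\label{obs}
Let $Z$ and $T$ be as in the proof of Theorem \ref{main}. Let $X$ be obtained from $Z$ by replacing a tubular neighborhood of $T$ by a compact manifold $U$, where $\pi_1(\partial U)\to\pi_1(U)$ is onto but not injective. Then $H_2(X;\Z\Gamma)\neq0$. In particular, if $\pi_1(X)\to\Gamma$ is an isomorphism, then $X$ is not aspherical.
\end{proposition}

\begin{proof}
The group $\pi_1(\partial U)=\Z^k$ maps trivially to $\Gamma$. So the coefficient system $\Z\Gamma$ extends over $X$ and is constant on $U$, and $H_1(\partial U;\Z\Gamma)\to H_1(U;\Z\Gamma)$ has a non-zero kernel. On the other hand, $H_1(Z\setminus T;\Z\Gamma)$ is the abelianization of $\prod P_i$, which is zero. By the Mayer-Vietoris sequence, $H_2(X;\Z\Gamma)$ maps onto that kernel.
\end{proof}

\appendix
\section{Deformations of the Black Hole Metric.}

Here we prove Lemma \ref{rigid}. Take $\ep=1$, write $g=g_{BH}$, and put $a=d-2$. Away from the horizon,
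$$g=V^2d\tau^2+g_B,\qquad V^2=1-r^{-a},$$
where $g_B$ is a metric on $B=\{r>1\}\subset\R^d$.

In the coordinates $(\tau,x)$, $x=r\omega$, the components of $h$ depend only on $x$. Interior estimates give $\partial^jh=O(r^{-1/2-j})$. Since $g$ differs from the flat metric by $O(r^{2-d})$, the Euclidean Laplacian of each component is $O(r^{-d-1/2})$. Comparison with $r^{2-d}-r^{3/2-d}$, followed by interior estimates, gives
\begin{equation}\label{decay}
\partial^jh=O(r^{2-d-j}).
\end{equation}
As $g$ is Ricci-flat, $\Delta\tr h=0$ and $\nabla^*\nabla\delta h=0$. By the maximum principle $\tr h=0$ and $\delta h=0$. Hence $h$ solves the linearized Einstein equation $\Ric'_g(h)=0$.

\medskip

{\bf Reduction.} It suffices to find a $\tau$-invariant vector field $X$ on $\{r>1\}$ with $h={\mathcal L}_Xg$. Indeed, given such a field, we may average it so that it is invariant under $x\mapsto-x$. It satisfies the standard identity
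\begin{equation}\label{prolong}
2\nabla_i\nabla_jX_l=\nabla_ih_{jl}+\nabla_jh_{il}-\nabla_lh_{ij}+({\rm Rm}*X)_{ijl}.
\end{equation}
Along any curve this is a linear ODE for $(X,\nabla X)$, whose coefficients are smooth across the horizon. The horizon has codimension two, so $(X,\nabla X)$ is bounded and Lipschitz near it. Thus $X$ extends across the horizon, and the extension is smooth by \eqref{prolong}.

At infinity ${\rm Rm}=O(r^{-d})$. Integrating \eqref{prolong} along radial geodesics and using \eqref{decay} gives $X=O(r)$ and $\nabla X=O(1)$, and then $\partial^2X=O(r^{1-d})$. Since $d\ge4$, it follows that
$$X=Kx+b+O(r^{3-d})$$
for a constant matrix $K$ and a constant vector $b$. Because $h\to0$, the matrix $K$ has no $\tau$-component and is skew. By the antipodal symmetry, $b$ is a multiple of $\partial_\tau$. So $Kx+b$ is a Killing field of $g$, and after subtracting it we have $X\to0$ at infinity. But $\nabla^*\nabla X=B_g(h)=0$. Hence $X=0$, and $h=0$.

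The reflection $\tau\mapsto-\tau$ is an isometry, so we may assume that $h$ is odd or even under it.

\medskip

{\bf The odd case.} Here $h=2V^2A\cdot d\tau$ for a 1-form $A$ on $B$, and the linearized equation is $\delta_{g_B}(V^3dA)=0$. At a point of the horizon, a symmetric form invariant under rotations of the normal plane is even. So $h$ vanishes on the horizon, and near it $A=O(1)$ and $dA=O(V^{-1})$. Together with \eqref{decay}, this shows that there are no boundary terms when we pair the equation with $A$ and integrate. Thus $\int_BV^3|dA|^2=0$. Since $B$ is simply connected, $A=du$ for a function $u$, and $h={\mathcal L}_{u\partial_\tau}g$.

\medskip

{\bf The even case.} Now $h$ is a variation $(\dot V,\dot g_B)$ which solves the linearization of the static equations $V\Ric=\nabla^2V$, $\Delta V=0$. We use the conformal change of Agostiniani and Mazzieri \cite{AM},
$$\hat g=(1-V^2)^{2/a}g_B,\qquad\varphi=\log\frac{1+V}{1-V}.$$
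With $P=|d\varphi|^2$, and all operators taken with respect to $\hat g$, the static equations become
\begin{equation}\label{static}
\Delta\varphi=0,\qquad \Ric=\coth\varphi\,\nabla^2\varphi+\tfrac1a\big(P\hat g-d\varphi^2\big).
\end{equation}
The Bochner formula then gives
\begin{equation}\label{boch}
\Delta P-\coth\varphi\,\langle\nabla P,\nabla\varphi\rangle=2|\nabla^2\varphi|^2 .
\end{equation}
For the black hole itself, $\hat g=dz^2+g_S$ is the half cylinder $z>0$ over the unit sphere $(S^{d-1},g_S)$, and $\varphi=az$. So $\nabla^2\varphi=0$ and $P=a^2$, and \eqref{boch} linearizes to
\begin{equation}\label{Pdot}
\Delta\dot P-a\coth(az)\,\partial_z\dot P=0 .
\end{equation}
In the original variables, $P=4|dV|_{g_B}^2(1-V^2)^{-2-2/a}$. By \eqref{decay}, $\dot P$ is bounded at infinity. For small $s$ the metrics $g+sh$ are smooth across the horizon, with the same period of $\tau$. So the value of $|dV|$ on the horizon does not depend on $s$, and $\dot P\to0$ as $z\to0$. The function $\cosh(az)$ also solves \eqref{Pdot}. By the maximum principle, $|\dot P|$ is at most any positive multiple of $\cosh(az)$. Hence $\dot P=0$.

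We now alter the variation of $(\hat g,\varphi)$ by Lie derivatives; this preserves the linearized equations and the condition $\dot P=0$. Using a vector field parallel to $\partial_z$, we arrange that $\dot\varphi=0$. Then $\dot P=0$ says that the $dz^2$ component of the variation of $\hat g$ vanishes. Using a vector field tangent to the spheres, we remove the mixed components. What remains is a family $e(z)$ of symmetric forms on $S^{d-1}$. Neither step changes the transverse-traceless part $e^{TT}(z)$ of the tangential component. So $e^{TT}$ and its $z$-derivative are bounded on $(0,\infty)$.

The linearization of \eqref{static} now reads
\begin{equation}\label{last}
\tr e'=0,\qquad\delta e'=0,\qquad e''+a\coth(az)\,e'=2\big(\Ric'_{g_S}(e)-ae\big).
\end{equation}
The first two equations say that $e'$ is transverse-traceless. Hence
$$e(z)=e^{TT}(z)+ug_S+{\mathcal L}_\xi g_S,$$
with a function $u$ and a vector field $\xi$ which are independent of $z$. The operator on the right of \eqref{last} equals $\nabla^*\nabla+2$ on transverse-traceless forms, and preserves their orthogonal complement. So each coefficient $b(z)$ of $e^{TT}$ in an eigenbasis satisfies
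$$(\sinh(az)\,b')'=\lambda\sinh(az)\,b,\qquad\lambda\ge2 .$$
Thus $\sinh(az)\,bb'$ is nondecreasing, and it vanishes at $z=0$. So $|b|$ is nondecreasing. If $b$ were not identically zero, the equation would then bound $|b'|$ away from zero for large $z$, and $b$ would be unbounded. Hence $e^{TT}=0$.

The last equation in \eqref{last} reduces to $\Ric'_{g_S}(ug_S)=aug_S$, that is,
$$-\tfrac12(d-3)\nabla^2u-\tfrac12(\Delta u)g_S=aug_S .$$
As $d\ge4$, this gives $\nabla^2u=-ug_S$, so $ug_S$ is a Lie derivative of $g_S$ as well. Therefore the original variation of $(\hat g,\varphi)$ is the Lie derivative along a vector field $X$ on $B$. The same then holds for $(g_B,V)$, and $h={\mathcal L}_Xg$. This completes the proof of Lemma \ref{rigid}. \qed

\end{document}
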